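\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\A}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
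\newcommand{\TT}{\mathbb{T}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Drinfel'd Centers Not Realized by Any Subnet of a Lattice Net}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Generalized orbifolds were introduced in the hope of realizing the Drinfel'd
center of every unitary fusion category inside a known conformal net. We show
that this fails for lattice nets, loop group nets and the moonshine net, with
no bound on the central charge. We exhibit infinitely many unitary modular
tensor categories $\mathcal C$ with the following property: if $\mathcal A$ is
a completely rational subnet, of any index, of any tensor product of such nets,
then $\mathrm{Rep}(\mathcal A)$ does not contain $\mathcal C$. Hence no
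sequence of tensor products, cosets, orbifolds and hypergroup orbifolds
starting from these nets realizes $\mathcal C$ or $Z(\mathcal C)$. In
particular, there is a unitary fusion category which acts on no tensor power of
the $E_8$ net. The proof shows that any such realization gives rise to a
positive definite Hermitian lattice violating Hilbert reciprocity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The representations of a completely rational conformal net form a unitary
modular tensor category (UMTC) \cite{KLM01}. The reconstruction problem asks
whether all UMTCs occur in this way. For subfactor theory the main case is the
following.

\begin{question}[\cite{EG11,Bi17}]\label{q:main}
Is the Drinfel'd center $Z(\cF)$ of every unitary fusion category $\cF$ the
representation category of a completely rational net?
\end{question}

Bischoff \cite{Bi17} proved that the finite index subnets of a net $\cB$ are
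exactly its generalized orbifolds $\cB^K$ by finite hypergroups $K$. He also
showed that a net realizing $Z(\cF)$ is the orbifold of a holomorphic net $\cB$
by the hypergroup of $\cF$. In this situation we say that $\cF$ \textbf{acts}
on $\cB$. Following a suggestion of Evans and Gannon \cite{EG11}, one can
therefore attack Question \ref{q:main} by looking for actions on known
holomorphic nets. A single net is too small for this purpose, as noted in
\cite{Bi17}, but one is free to take tensor powers. Every finite group acts on
a tensor power of the $E_8$ net, and one may hope for the same for fusion
categories.

There is a good deal of positive evidence. Question \ref{q:main} has an
affirmative answer for subfactors of index less than four \cite{Bi16}, for
pointed categories \cite{EG22} and for Tambara--Yamagami categories
\cite{EG23}. Recently the center of the Haagerup category was found inside the
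$E_6\oplus A_2$ lattice theory, and thus inside the $E_8$ net
\cite{Hu26,Ri26,DJX26,Ar26}. So subnets of lattice nets include exotic
examples, and we are far from a classification of them. In the negative
direction, a non-unitary counterexample to reconstruction for vertex operator
algebras is given in \cite{VR26}.

The goal of this paper is to give an obstruction for unitary categories which
applies to all completely rational subnets of lattice nets at once.

\subsection*{The main results}

We write $\A_L$ for the net of a positive definite even lattice $L$ and
$\A^\natural$ for the moonshine net.

\begin{defi}
A \textbf{standard net} is a net of the form
$\A_L\otimes(\A^\natural)^{\otimes m}$ with $m\geq0$.
\end{defi}

Throughout, $n=173\cdot347$, and $p$ is one of the infinitely many primes with
$p\equiv-1\pmod n$. The $n$-th roots of unity in $\FF_{p^2}$ preserve the norm
form. Gauging this symmetry of the associated pointed category gives an
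integral UMTC $\cC_p$ of dimension $n^2p^2$, see Section \ref{sec:Cp}.

\begin{thm}\label{thm:main}
Let $\A$ be a completely rational subnet of a standard net. Then $\Rep(\A)$ has
no full subcategory which is braided equivalent to $\cC_p$.
\end{thm}

Here the subnet may have infinite index and a non-trivial coset.

Every loop group net is a subnet of a lattice net, because level $k$ embeds
into the $k$-th tensor power of level one, and level one embeds into a simply
laced level one net. Standard nets are closed under tensor products, and
$Z(\cC_p)\cong\cC_p\boxtimes\cC_p^{\mathrm{rev}}$. The following two statements
are therefore immediate.

\begin{cor}
Start from lattice nets, loop group nets and the moonshine net, and take tensor
products, cosets, orbifolds and generalized orbifolds finitely many times, in
any order. No completely rational net obtained in this way has representation
category $\cC_p$ or $Z(\cC_p)$, even up to a Deligne factor.
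\end{cor}

\begin{cor}
The unitary fusion category $\cC_p$ acts on no holomorphic lattice net. In
particular, it acts on no tensor power of the $E_8$ net. This remains true
after tensoring with any number of moonshine nets.
\end{cor}

We do not settle Question \ref{q:main} itself. Nets which embed in no standard
net are not covered, and a local extension of a subnet can be of this kind.
See Section \ref{sec:outlook}.

The proof has two parts. The arithmetic part says that the symmetry which is
gauged in $\cC_p$ is not induced by an isometry of order $n$ of a positive
definite lattice. It uses Hermitian forms and reciprocity in the way familiar
from the work of Bayer-Fluckiger and Taelman \cite{BT20,Ba20}. This rules out
only the obvious construction of $\cC_p$ as a lattice orbifold. The main part
is to turn an \emph{arbitrary} subnet realizing $\cC_p$ into a construction of
the obvious kind. Here we use that twisted sectors of large order have large
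conformal weight, as in the study of extra automorphisms of lattice orbifolds
by Lam and Shimakura \cite{LS24}. We play this off against the fact that
certain fixed point nets are generated in small weight.

\subsection*{The structure of this article}

Section \ref{sec:pre} collects the results we use and defines $\cC_p$. In
Section \ref{sec:finite} we reduce to finite index. Section \ref{sec:aut}
treats automorphisms of standard nets, and Section \ref{sec:proof} contains the
proof of Theorem \ref{thm:main}. In Section \ref{sec:outlook} we discuss what
remains open. The statement on lattices is proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec:pre}

\subsection{Conformal Nets and Their Extensions}\label{sec:nets}

We use the terminology of \cite{Bi17}, and all our nets are diffeomorphism
covariant. The vacuum space of a net or subnet $\A$ is denoted by $\Hil_\A$,
and the lowest eigenvalue of $L_0$ in an irreducible sector $X$ by $h(X)$.

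\subsubsection*{Extensions}
Complete rationality passes to finite index subnets and extensions
\cite{Lo03}, and a finite index subnet contains the Virasoro subnet
\cite{KL04}. Let $\A$ be completely rational. Its finite index local extensions
$\cB$ correspond to connected commutative Q-systems $\theta$ in $\Rep(\A)$,
where $\theta$ is the representation of $\A$ on $\Hil_\cB$. The category
$\Rep(\cB)$ is that of local $\theta$-modules, see \cite{LR95,Bi17}. For a
fusion subcategory $\cE\subset\Rep(\A)$, the largest subobject $\theta\cap\cE$
of $\theta$ in $\cE$ is a sub-Q-system and gives an intermediate net.

If $\cC\subset\Rep(\A)$ is modular, then $\Rep(\A)=\cC\boxtimes\cD$, where
$\cD$ is the centralizer of $\cC$ \cite{Mu03}. An extension of $\A$ by a
Q-system in $\cD$ has a representation category of the same form
$\cC\boxtimes\cD'$.

\subsubsection*{Twisted representations}
Let $s\in\Aut(\cB)$. An \textbf{$s$-twisted representation} is a compatible
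family of normal representations $\pi_J$ of $\cB(J)$, indexed by the intervals
$J\subset\RR$ of length less than $2\pi$, with $\pi_{J+2\pi}=\pi_J\circ s$. It
restricts to an ordinary representation of every subnet fixed by $s$. Applied
to the Virasoro subnet this defines $L_0$, which is positive by \cite{We06}.

Let $\A\subset\cB$ be as above and let $\chi\in\Rep(\A)$ be invertible. The
monodromy of $\chi$ with an irreducible $X$ is a scalar $M(\chi,X)$, which is
multiplicative under fusion. So there is an automorphism
\[
  s_\chi\in\Aut(\cB)
\]
which acts on the $X$-isotypic part of $\Hil_\cB$ by $M(\chi,X)$, and
$\chi\mapsto s_\chi$ is a homomorphism. The $\alpha$-induction of $\chi$ fixes
the charged fields of type $X$ on one side of its localization interval, and
multiplies them by $M(\chi,X)^{\pm1}$ on the other side. Hence (cf.\
\cite{LR95,Mu05})
\begin{equation}\label{eq:twisted}
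  \chi\theta\text{ is the restriction to $\A$ of an
  $s_\chi^{\pm1}$-twisted representation of }\cB.
\end{equation}

\subsubsection*{Galois correspondence}
If $K\subset\Aut(\cB)$ is a compact group, then every subnet between $\cB^K$
and $\cB$ equals $\cB^{K'}$ for a closed subgroup $K'\subset K$
\cite{ILP98,BDG23}.

\subsection{Lattice Nets and the Moonshine Net}\label{sec:lattice}

Standard nets come from strongly local unitary vertex operator algebras
\cite{CKLW18,Gu21}. Their subnets therefore correspond to unitary vertex
subalgebras, and their automorphisms to unitary automorphisms \cite{CKLW18}. In
this sense we speak of the subnet generated by a set of vectors.

For a Euclidean space $\fh$, let $\cU_\fh$ be the Heisenberg net generated by
the currents $x\in\fh$, with modes $x(k)$. The group $\mathrm O(\fh)$ acts on
it. By \cite[Lemma 4.2]{Li12},
\begin{equation}\label{eq:linshaw}
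  \cU_\fh^{\mathrm O(\fh)}\text{ is generated by two vectors, of weights $2$
  and $4$.}
\end{equation}

The weight one vectors of $\A_L$ span the complexification of a compact Lie
algebra, which has $\fh=L\otimes\RR$ as a Cartan subalgebra. All Cartan
subalgebras are conjugate under $\Aut(\A_L)$. The torus $T=\fh/L^*$ acts with
$\A_L^T=\cU_\fh$. The irreducible sectors form the group $L^*/L$, and each
sector is determined by its set of $\fh$-charges, which is the corresponding
coset \cite{DX06}.

The net $\A^\natural$ is holomorphic, has central charge $24$ and has no
currents. Its weight two algebra, the Griess algebra, is simple. Its
automorphism group is the Monster, whose order has no prime factor larger than
$71$. By its construction from the Leech lattice it contains
$\cU_\RR^{\{\pm1\}}$. See \cite{FLM88,CKLW18}.

A connected commutative Q-system in a pointed UMTC is determined by an
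isotropic subgroup \cite{DMNO13}, and an isotropic subgroup of $L^*/L$ gives an
even overlattice. Thus
\begin{equation}\label{eq:ext}
  \text{a finite index local extension of a standard net is standard.}
\end{equation}

\subsection{The Modular Tensor Categories $\cC_p$}\label{sec:Cp}

Note that $p>n$, since $n-1$ is not prime. Let $Q$ be the additive group of
$\FF_{p^2}$ with the non-degenerate quadratic form
$q(a)=\exp(2\pi i\,a^{p+1}/p)$, and let $\cC(Q,q)$ be the associated pointed
UMTC. Let $G=\langle\zeta\rangle$ be the subgroup of order $n$ of
$\FF_{p^2}^\times$. It preserves $q$, because $n\mid p+1$. It acts freely on
$Q\setminus\{0\}$, and irreducibly on $Q$, because $\zeta\notin\FF_p$.

The obstruction groups $H^3(G,Q)$ and $H^4(G,\TT)$ vanish. So $\cC(Q,q)$ has a
braided $G$-crossed extension for this action \cite{ENO10}. We fix one and let
$\cC_p$ be its equivariantization. It is non-degenerate and weakly
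group-theoretical, and hence a UMTC \cite{GHR13,Ga14}. Its irreducible objects
are of three kinds.
\begin{enumerate}
\item The characters $\chi\in\hat G$. They form a subcategory $\Rep(G)$.
\item For each $G$-orbit in $Q\setminus\{0\}$ there is one \textbf{orbit
  object} $O$. It is determined by its orbit, so
  \begin{equation}\label{eq:fixed}
    \chi O\cong O\qquad(\chi\in\hat G).
  \end{equation}
\item The \textbf{twisted objects}, of degree $g\neq1$. The component of degree
  $g$ of the crossed extension has dimension $|Q|$ and $|Q^g|=1$ irreducible
  object. So twisted objects have dimension $p$.
\end{enumerate}
A generator of $\hat G$ has trivial monodromy exactly with the objects of the
first two kinds.

Let $R=\bigoplus_{\chi\in\hat G}\chi$ be the regular Q-system in $\Rep(G)$.
De-equivariantization gives the following.

\begin{lem}[\cite{Mu05}]\label{lem:ungauge}
Let $\A$ be completely rational with $\Rep(\A)=\cC_p\boxtimes\cD$, and let
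$\cV$ be its extension by $R$. Then $G$ acts on $\cV$ with $\cV^G=\A$, and
$\Rep(\cV)=\cC(Q,q)\boxtimes\cD$. The automorphism $g\in G$ transforms the
sector $a\boxtimes Y$ into $ga\boxtimes Y$. In particular,
$h(ga\boxtimes Y)=h(a\boxtimes Y)$.
\end{lem}

\section{Reduction to Finite Index}\label{sec:finite}

We first show that a completely rational subnet is cofinite in the sense of Xu
\cite{Xu00}. The idea is to view the central elements of Fredenhagen, Rehren
and Schroer \cite{FRS92} as stochastic maps as in \cite{Bi17}.

\begin{prop}\label{prop:cofinite}
Let $\A$ be a completely rational subnet of a conformal net $\cB$. Then $\cB$
has a finite index subnet isomorphic to $\A\otimes\cM$ for some net $\cM$.
\end{prop}

\begin{proof}
Fix an interval $I$. Choose small intervals $J_1,J_2$ adjacent to its two
endpoints, and let $\tilde I$ be the interval made up of $J_1$, $I$ and $J_2$.
For an irreducible sector $\rho$ of $\A$, choose $\rho_1\cong\rho$ localized in
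$J_1$, a conjugate $\bar\rho_2$ localized in $J_2$, and an isometry
$r\in\Hom(\id,\rho_1\bar\rho_2)$ on $\Hil_\A$. For the vacuum sector take
$r=1$.

By Haag duality $r$ lies both in $\A(\tilde I)$ and in $\A(I')$. It therefore
has two lifts to $\Hil_\cB$, namely $r_+\in\cB(\tilde I)$ and $r_-\in\cB(I')$,
and $r_+\Omega=r_-\Omega$.

The space $\Hil_\cB$ is a direct sum of irreducible sectors of $\A$
\cite{KLM01}. In a sector $\sigma$ localized in $I$, the operator $r_+^*r_-$ is
$\sigma(r)^*r$. This is the normalized trace over $\rho$ of the monodromy, that
is, the scalar
\[
  \frac{S_{\rho\sigma}S_{00}}{S_{0\rho}S_{0\sigma}}
\]
or its complex conjugate, depending on the orientation \cite{FRS92}.

For $b\in\cB(I)$ put $\phi_\rho(b)=r_+^*br_+$. By locality,
\[
  \phi_\rho(b)\Omega=r_+^*br_-\Omega=r_+^*r_-b\Omega .
\]
The map $E_I=\sum_\rho S_{0\rho}^2\phi_\rho$ is normal, unital and completely
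positive. By unitarity of $S$ we have $E_I(b)\Omega=eb\Omega$, where $e$ is the
projection onto the isotypic component $\Hil_\A\otimes\cK$ of the vacuum
sector. Since $\Omega$ is separating, $E_I(b)$ does not depend on $J_1$ and
$J_2$. Shrinking these intervals gives $E_I(b)\in\cB(I)$.

The same formula shows that the maps $E_I$ are compatible, idempotent and
vacuum preserving. So they are conditional expectations onto a subnet
$\tilde\A\supset\A$ with vacuum space $\Hil_\A\otimes\cK$
\cite[Section 3.2 and Appendix A]{Bi17}. We have $E_I\geq S_{00}^2\id$, so the
index is finite by the Pimsner--Popa inequality.

On $\Hil_\A\otimes\cK$, locality and Haag duality give
\[
  \A(I)\otimes1\subset\tilde\A(I)\subset\A(I)\otimes B(\cK).
\]
Since $\A(I)$ is a factor, the splitting theorem of Ge and Kadison \cite{GK96}
yields $\tilde\A(I)=\A(I)\otimes\cM(I)$. The algebras
$1\otimes\cM(I)=\tilde\A(I)\cap(1\otimes B(\cK))$ are isotonous and covariant,
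and $\Omega$ is a product vector. Hence $\tilde\A\cong\A\otimes\cM$.
\end{proof}

\section{Automorphisms of Large Order}\label{sec:aut}

In this section $\cB=\A_L\otimes(\A^\natural)^{\otimes m}$, and
$\omega_1,\dots,\omega_m$ are the conformal vectors of the moonshine factors.

\subsection{Frames}

An automorphism of $\cB$ fixes the Sugawara vector of the currents, which is
the conformal vector of $\A_L$. So it preserves both $\A_L$ and
$(\A^\natural)^{\otimes m}$. The weight two algebra of the latter is a direct
sum of $m$ simple algebras. The automorphism therefore permutes the $\omega_i$,
and with them the moonshine factors.

\begin{defi}
A \textbf{frame} of $\cB$ is a space
$\fh\oplus\mathrm{span}(\omega_1,\dots,\omega_m)$, where $\fh$ is a Cartan
subalgebra. A finite abelian group is \textbf{rough} if every prime dividing
its order is at least $149$.
\end{defi}

If an element of a rough subgroup of $\Aut(\cB)$ maps a moonshine factor to
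itself, then it acts trivially on that factor, since its order is prime to that
of the Monster.

\begin{lem}\label{lem:frame}
Every rough group $\Gamma\subset\Aut(\cB)$ leaves a frame invariant. If it acts
trivially on a frame, then $\cB^\Gamma$ is standard.
\end{lem}

\begin{proof}
A finite abelian group of automorphisms of a compact Lie algebra leaves a
Cartan subalgebra invariant \cite{BS53}. This gives the first statement.

If $\Gamma$ acts trivially on a frame, it acts trivially on the moonshine
factors. We may assume that $\fh=L\otimes\RR$. Then
$\A_L^\Gamma\supset\cU_\fh=\A_L^T$. So $\A_L^\Gamma$ is the fixed point net of
a finite subgroup of $T$, which is the net of a sublattice.
\end{proof}

\subsection{Twisted Representations Have Large Weight}

\begin{lem}\label{lem:heavy}
Let $s\in\Aut(\cB)$ generate a rough group and act with prime order $\ell$ on
an invariant frame. Then in every $s$-twisted representation
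\[
  L_0\geq\frac{\ell^2-1}{24\ell}>6 .
\]
\end{lem}

\begin{proof}
The second inequality holds because $\ell\geq149$. Let $\cS$ be an
$s$-invariant subnet. Its conformal vector and the complementary one generate
commuting Virasoro subnets fixed by $s$. Thus $L_0=L_0^\cS+L_0'$ with commuting
positive summands, and it suffices to bound $L_0^\cS$ for a suitable $\cS$.

Suppose that $s$ moves some $\omega_i$. Then it permutes $\ell$ moonshine
factors cyclically, and we let $\cS$ be their tensor product. As $\cS$ is
holomorphic, its twisted representations are the multiples of the permutation
soliton. The latter has lowest weight $c(\ell^2-1)/(24\ell)$ with $c=24$
\cite{LX04}.

Otherwise $s$ acts non-trivially on $\fh$. Let $\fm=(1-s)\fh$ and
$\cS=\cU_\fm$. By a partition of unity, the twisted representation gives a
positive energy representation of the Weyl relations over the smooth functions
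$f\colon\RR\to\fm$ with $f(x+2\pi)=s^{-1}f(x)$. There are no zero modes,
because $s$ fixes no vector of $\fm$. The representation is therefore a
multiple of the twisted Fock representation \cite[Section 9.5]{PS86}.

The Virasoro subnet of $\cS$ lies in the local Weyl algebras, so it acts on the
Fock space. There it is determined by its action on the Weyl operators, and
hence is given by the twisted Sugawara formula. The lowest weight is
$\frac14\sum\lambda(1-\lambda)$, summed over the eigenvalues
$e^{2\pi i\lambda}$, $0<\lambda<1$, of $s$ on $\fm$. Since $s$ preserves the
lattice of $\fh$-charges of $\Hil_\cB$, every primitive $\ell$-th root of unity
is an eigenvalue. Thus
\[
  L_0^\cS\geq\sum_{j=1}^{\ell-1}\frac{j(\ell-j)}{4\ell^2}
  =\frac{\ell^2-1}{24\ell}.\qedhere
\]
\end{proof}

\subsection{Fixed Points Generated in Small Weight}

\begin{lem}\label{lem:generate}
Let $t\in\Aut(\cB)$ satisfy $t^n=\id$ and act non-trivially on an invariant
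frame. Then there is a $t$-invariant subnet $\cS$ on which $t$ is non-trivial,
such that $\cS^t$ is generated by its vectors of weight at most $6$.
\end{lem}

\begin{proof}
We begin with a general remark. Let $K\subset\mathrm O(\fh_0)$ be a closed
subgroup, and consider the subnet of $\cU_{\fh_0}$ generated by the
$K$-invariant vectors of weight at most $6$. By \eqref{eq:linshaw} it contains
the $\mathrm O(\fh_0)$-invariants. By the Galois correspondence it is the fixed
point net of a closed subgroup. Hence it equals $\cU_{\fh_0}^K$, provided that
every $k\in\mathrm O(\fh_0)$ fixing these vectors lies in $K$. We check this
condition in two cases.

Suppose that $t$ moves some $\omega_i$, in an orbit of length $d$. Choose a
copy of $\cU_\RR^{\{\pm1\}}$ in the $i$-th factor, and let $\cS$ be the tensor
product of its $d$ translates under $t$. Then $\cS^t\cong\cU_{\RR^d}^K$, where
$K$ is generated by the sign changes and the cyclic shift. The $K$-invariant
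vectors include
\[
  \sum_{j\in\ZZ/d}x_j(-1)^4\Omega
  \qquad\text{and}\qquad
  \sum_{j\in\ZZ/d}x_j(-1)^4x_{j+1}(-1)^2\Omega,
\]
where $x_j$ is the standard basis. An orthogonal map fixing the first vector
permutes the maxima $\pm x_j$ of the corresponding quartic on the unit sphere.
So it is a signed permutation. If it also fixes the second vector, the
permutation is a cyclic shift.

Suppose now that $t$ acts non-trivially on $\fh$. Since it preserves a lattice,
there is an invariant subspace $\fh_0\subset\fh$ on which its characteristic
polynomial is the $d$-th cyclotomic polynomial, with $1<d\mid n$. Let
$\cS=\cU_{\fh_0}$ and $K=\langle t|_{\fh_0}\rangle$. The complexification of
$\fh_0$ has a basis $x_j$, $j\in U=(\ZZ/d)^\times$, with
$tx_j=e^{2\pi ij/d}x_j$. Let $k\in\mathrm O(\fh_0)$ fix the invariant vectors
\[
  x_j(-2)x_{-j}(-1)\Omega,\qquad
  x_{j_1}(-1)\cdots x_{j_r}(-1)\Omega\quad
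  (r=3,4,\ j_1+\dots+j_r=0).
\]
The first family gives $kx_j=f(j)x_j$ with $f(-j)=f(j)^{-1}$. The case $r=4$
shows that $f(i)f(j)$ depends only on $i+j$. As $|U|>\frac23d$, every element
of $\ZZ/d$ is a sum of two units. So $F(i+j)=f(i)f(j)$ defines a function on
$\ZZ/d$, and $F|_U=f$ by the case $r=3$.

Given $y,z\in\ZZ/d$, the bound on $|U|$ provides $j\in U$ with $y-j\in U$ and
$z+j\in U$. Then
\[
  F(y)F(z)=f(y-j)f(j)f(-j)f(z+j)=F(y+z).
\]
So $F$ is a character of $\ZZ/d$, which means that $k\in K$.
\end{proof}

\begin{lem}\label{lem:normalize}
Let $t\in\Aut(\cB)$ have finite order and let $\cN\subset\cB^t$ be a subnet.
Suppose that $\cN\supset\cS^t$ for a $t$-invariant subnet $\cS$ on which $t$ is
non-trivial. Then $\Hil_\cB$ contains a sector of $\cN$ of dimension one on
which $t$ acts by a scalar different from $1$.
\end{lem}

\begin{proof}
Let $I$ be an interval. The cyclic group generated by $t|_\cS$ acts outerly on
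the type III factor $\cS(I)$. So there is a unitary $u\in\cS(I)$ with
$t(u)=\lambda u$ and $\lambda\neq1$.

Let $I_1\supset I$ be any interval. Choose an interval $J$ disjoint from $I_1$,
such that both lie in a common interval $\tilde I$. Let $u'\in\cS(J)$ be a
M\"obius translate of $u$. Then $z=uu'^*$ lies in
$\cS^t(\tilde I)\subset\cN(\tilde I)$. For $x\in\cN(I_1)$, locality gives
\[
  uxu^*=zxz^*\in\cN(\tilde I)\cap\cB(I_1)=\cN(I_1),
\]
and likewise for $u^*$. So $u$ normalizes $\cN(I_1)$, and it commutes with
$\cN(I')$. It follows that $u\Hil_\cN$ is invariant under $\cN$ and carries the
localized automorphism $\Ad u^*$. On this space $t$ acts by $\lambda$.
\end{proof}

\section{The Structure of Subnets Realizing $\cC_p$}\label{sec:proof}

Assume, contrary to Theorem \ref{thm:main}, that $\A$ is a completely rational
subnet of a standard net $\cB$ with $\cC_p\subset\Rep(\A)$. Since
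$\Rep(\A)\subset\Rep(\A\otimes\cM)$, Proposition \ref{prop:cofinite} allows us
to assume that the index is finite. Let $\theta$ be the Q-system and write
$\Rep(\A)=\cC_p\boxtimes\cD$. Replacing $\A$ by its extension by
$\theta\cap\cD$, we may also assume that
\begin{equation}\label{eq:reduced}
  \theta\cap\cD=\id .
\end{equation}

The net $\cV$ of Lemma \ref{lem:ungauge} need not be contained in $\cB$, and
its automorphisms need not extend to any net containing it. We deal with these
two points in turn.

\subsection{Embedding the Extension by $R$}

Let $\chi$ generate $\hat G$ and let $t=s_\chi\in\Aut(\cB)$. Then $t^n=\id$,
and $\Hil_{\cB^t}$ consists of those sectors $X\boxtimes Y$ in $\theta$ for
which $X$ is a character or an orbit object.

\begin{prop}\label{prop:t}
The net $\cB^t$ is standard.
\end{prop}

\begin{proof}
By Lemma \ref{lem:frame} there is a $t$-invariant frame, and it suffices to
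show that $t$ acts trivially on it. Suppose that it does not. Then some power
$t^k=s_{\chi^k}$ has prime order on the frame.

Let $O\boxtimes Y\prec\theta$, where $O$ is an orbit object. By
\eqref{eq:fixed} this sector is also contained in $\chi^k\theta$. So
\eqref{eq:twisted} and Lemma \ref{lem:heavy} give $h(O\boxtimes Y)>6$.

Let $\cN\subset\cB^t$ be the intermediate net given by
$\theta\cap(\Rep(G)\boxtimes\cD)$. We have just shown that $\Hil_\cN$ contains
every $t$-invariant vector of weight at most $6$. Hence $\cN$ contains the net
$\cS^t$ of Lemma \ref{lem:generate}. By Lemma \ref{lem:normalize} there is a
sector $\sigma$ of $\cN$ in $\Hil_\cB$, of dimension one, on which $t$ acts by
a scalar different from $1$.

The restriction of $\sigma$ to $\A$ has dimension $[\cN:\A]$. The Q-system of
$\cN$ is graded by $\hat G$, and its trivial component is $\id$ by
\eqref{eq:reduced}. So $\A$ is the fixed point net of an action of $G$ on
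$\cN$, and $[\cN:\A]\leq n$.

On the other hand, $t$ is non-trivial on $\sigma$. So the restriction contains
a sector $X\boxtimes Y$ with $X$ a twisted object. Its dimension is then at
least $p>n$, a contradiction.
\end{proof}

\begin{cor}\label{cor:V}
The extension $\cV$ of $\A$ by $R$ is a finite index subnet of a standard net
$\cB_1$.
\end{cor}

\begin{proof}
Let $\theta_0$ be the Q-system of $\A\subset\cB^t$. It has trivial monodromy
with $R$, so $R\otimes\theta_0$ is a commutative Q-system. Choose a connected
direct summand, and let $\cB_1$ be the corresponding extension of $\A$. This
summand receives unital homomorphisms from $R$ and from $\theta_0$, which are
injective because connected Q-systems are simple. Thus $\cB_1$ contains both
$\cV$ and $\cB^t$ with finite index. It is standard by Proposition \ref{prop:t}
and \eqref{eq:ext}.
\end{proof}

\subsection{Extending the Symmetry}

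We have $\Rep(\cV)=\cC(Q,q)\boxtimes\cD$. The invertible sectors $b\in Q$ of
$\cV$ give a rough group
\[
  \Gamma=\{s_b:b\in Q\}\subset\Aut(\cB_1).
\]

\begin{prop}\label{prop:Q}
The net $\cB_2=\cB_1^\Gamma$ is standard.
\end{prop}

\begin{proof}
Again we choose a $\Gamma$-invariant frame and show that the action on it is
trivial. Suppose that it is not. Then the complexified frame contains a vector
of weight $1$ or $2$ which transforms by a non-trivial character of $\Gamma$.
So $\Hil_{\cB_1}$ contains a sector $a\boxtimes Y$ of $\cV$ with $a\neq0$ and
$h(a\boxtimes Y)\leq2$.

Let $g\in G$ and $b=ga-a$. The product of $b$ and $a\boxtimes Y$ is
$ga\boxtimes Y$. By \eqref{eq:twisted} it occurs in an $s_b^{\pm1}$-twisted
representation of $\cB_1$, and by Lemma \ref{lem:ungauge} it has weight at most
$2$. As $s_b^p=\id$, Lemma \ref{lem:heavy} shows that $s_b$ acts trivially on
the frame.

The elements $ga-a$ span a non-zero $G$-invariant subspace of $Q$, which is all
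of $Q$. So $\Gamma$ acts trivially on the frame, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The sectors of $\cV$ in $\Hil_{\cB_2}$ have trivial monodromy with $Q$. Since
$q$ is non-degenerate, $\cB_2$ is the extension of $\cV$ by a Q-system
$\theta_2$ in $\cD$. As an extension of $\A$ it is therefore given by
$R\boxtimes\theta_2$.

Let $\A_2$ be the extension of $\A$ by $\theta_2$. Then
$\Rep(\A_2)=\cC_p\boxtimes\cD_2$, and $\cB_2$ is the extension of $\A_2$ by
$R$. By Proposition \ref{prop:Q} we can write
$\cB_2=\A_L\otimes(\A^\natural)^{\otimes m}$. Apply Lemma \ref{lem:ungauge} to
$\A_2$. It shows that the group of sectors of $\cB_2$ is a direct sum
\[
  L^*/L=Q\oplus P,
\]
and that $\cB_2$ has an automorphism $g$ of order $n$ which acts on $Q$ by
$\zeta$ and on $P$ trivially.

By Lemma \ref{lem:frame}, $g$ leaves a Cartan subalgebra invariant. After
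conjugating by an inner automorphism, which acts trivially on sectors, we may
assume that this subalgebra is $L\otimes\RR$. Then $g$ acts on it by an
isometry preserving $L$, the set of charges of the vacuum sector. Sectors are
determined by their charges, so the action of $g$ on sectors is the induced
action on $L^*/L$. This contradicts Proposition \ref{prop:lattice}.
\end{proof}

\section{Possible Generalization to Arbitrary Nets}\label{sec:outlook}

Unrestricted local extension is the one usual construction which Theorem
\ref{thm:main} does not cover. It produces holomorphic nets which are not
standard, and for these we have no analogue of Lemma \ref{lem:frame}. The
obstruction itself is a single sign in Hilbert's product formula, and we do not
know how to attach such a sign to a general net.

\begin{question}
Is there a completely rational net $\A$ with $\cC_p\subset\Rep(\A)$?
\end{question}

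If there is none, then Question \ref{q:main} has a negative answer, already for
weakly group-theoretical categories. If there is one, it embeds in no standard
net.

\appendix
\section{Lattices with an Isometry}\label{app}

\begin{prop}\label{prop:lattice}
There is no positive definite integral lattice $L$ with an isometry $g$ such
that $g^n=1$ and $L^*/L\cong Q\oplus P$, where $g$ acts on $Q$ by $\zeta$ and
on $P$ trivially.
\end{prop}

\begin{proof}
Suppose that $(L,g)$ exists. Let $E$ be the $n$-th cyclotomic field, $E^+$ its
maximal real subfield and $\Phi_n$ the $n$-th cyclotomic polynomial. The kernel
$W$ of $\Phi_n(g)$ on $L\otimes\QQ$ is a vector space over $E$. It carries a
unique Hermitian form $H$ with $(x,y)=\Tr_{E/\QQ}H(x,y)$. Let
$\delta\in(E^+)^\times$ be the determinant of $H$ in some basis, with
$\delta=1$ if $W=0$.

We determine the places $v$ of $E^+$ at which $\delta$ is not a local norm from
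$E$. At a place which splits in $E$, every element is a norm.

\emph{Real places.} Since $L$ is positive definite, so is $H$ at each real
place. Hence $\delta$ is positive there, and is a norm.

\emph{Places dividing $n$.} In
$\mathrm{Gal}(E/\QQ)=(\ZZ/173)^\times\times(\ZZ/347)^\times$, the decomposition
groups of $173$ and $347$ are
\[
  (\ZZ/173)^\times\times\langle173\rangle
  \qquad\text{and}\qquad
  \langle347\rangle\times(\ZZ/347)^\times .
\]
We have $347\equiv1\pmod{173}$. Since $173\equiv1\pmod4$, quadratic reciprocity
shows that $173$ is a square modulo $347$. Since $347\equiv3\pmod4$, the
residue $-1$ is not a square. So neither group contains the complex conjugation
$(-1,-1)$, and all these places split in $E$.

\emph{Places over a prime $r\nmid n$.} The orthogonal projection $\epsilon$
onto $W$ is a polynomial in $g$ with coefficients in $\ZZ[1/n]$. So
$M=\epsilon(L\otimes\ZZ_r)$ is an orthogonal summand of $L\otimes\ZZ_r$, and it
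is a module over $\mathcal O_E\otimes\ZZ_r$. As $r$ is unramified in $E$, the
dual $M^*$ for the trace form is also the dual for $H$. The idempotent
$\epsilon$ acts as $0$ on the $r$-part of $P$ and, for $r=p$, as $1$ on $Q$.
Therefore
\[
  M^*/M=0\quad(r\neq p),\qquad M^*/M\cong Q\quad(r=p).
\]

If $v\mid r$ is inert in $E$, then $\delta$ is a local norm if and only if
$v(\delta)$ is even. The parity of $v(\delta)$ is that of the length of the
$v$-part of $M^*/M$ as an $\mathcal O_E$-module. All places over $p$ are inert,
because $p\equiv-1\pmod n$. The module $Q$ is simple, so it has length one at
exactly one of these places and length zero at the others.

Hence $\delta$ fails to be a local norm at exactly one place of $E^+$. By
Hilbert reciprocity the number of such places is even, a contradiction.
\end{proof}

\end{document}
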